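\documentclass[reqno, 10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\FF{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\QQ{{\mathcal Q}}
\def\RR{{\mathcal R}}
\newcommand{\av}[2]{\langle #1 \rangle_{#2}}

\DeclareMathOperator*{\essinf}{ess-inf}
\DeclareMathOperator*{\esssup}{ess-sup}
\DeclareMathOperator{\lin}{lin}

\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]

\title{Unconditional Bases in Non-Separable Lebesgue Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an orthogonal system that is an unconditional basis of $L_p(\{-1,1\}^{\omega_1})$ for every $1 < p < \infty$. This answers the question, left open by Enflo and Rosenthal in 1973, whether a non-separable $L_p$-space over a finite measure can have an unconditional basis when $p \ne 2$. It follows that every $L_p$-space of density character at most $\aleph_1$ has such a basis, and that for finite measures and density continuum the question is independent of ZFC. The main tool is an interchange criterion providing a single Muckenhoupt majorant for uncountably many dyadic filtrations. We derive it from a covering theorem based on the van den Berg-Kesten-Reimer inequality.
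\end{abstract}

\maketitle

\section{Introduction} \label{sec. intro}

We prove that the space $L_p(\{-1,1\}^{\omega_1})$ has an unconditional basis for $1 < p < \infty$. By this we mean a family of non-zero vectors $e_\gamma$ with dense linear span such that, for some constant $C$,
\begin{equation} \label{eq. unconditional}
	\Big\| \sum_\gamma \e_\gamma a_\gamma e_\gamma \Big\| \le C \, \Big\| \sum_\gamma a_\gamma e_\gamma \Big\|
\end{equation}
for all finitely supported scalars $a_\gamma$ and all signs $\e_\gamma$. To our knowledge, this is the first example with $p \ne 2$ of a non-separable $L_p$-space over a finite measure that has such a basis.

In the separable case, the Haar system is unconditional by the theorem of Paley and Marcinkiewicz \cite{Paley, Marcinkiewicz}. The non-separable case was taken up by P. Enflo and H. P. Rosenthal \cite{ER}. They proved that for a finite measure $\nu$ and $p \ne 2$ the space $L_p(\nu)$ does not even embed into a space with an unconditional basis once its density character is at least $\aleph_\omega$. Their argument leaves open whether non-separability alone has this effect, and the test case is density $\aleph_1$. We refer to the problem collection \cite{Rodriguez} for this question and to \cite{JS} for later work on these spaces. Our result shows that the cardinal $\aleph_\omega$ in their theorem cannot be lowered to $\aleph_1$.

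The difficulty is the following. Let $r_\alpha$ be the coordinate functions. Sorting Walsh functions by their last coordinate, we may write any function of finitely many coordinates as
\begin{equation} \label{eq. last coordinate}
	f = c + \sum_{\alpha < \omega_1} r_\alpha f_\alpha, \quad \text{and then} \quad \| f \|_p \approx \Big\| \Big( c^2 + \sum_{\alpha < \omega_1} f_\alpha^2 \Big)^{1/2} \Big\|_p.
\end{equation}
Here $f_\alpha$ lies in the separable subspace $L_p(\{-1,1\}^\alpha)$, and any enumeration of $\alpha$ equips this subspace with a Haar basis. However, the sign changes of all these bases must be bounded \emph{jointly} on the square function in (\ref{eq. last coordinate}). For $p > 2$ this is a matter of weights. For each single $\alpha$, it is classical that a given weight has a majorant of comparable norm satisfying the Muckenhoupt condition of the $\alpha$-th filtration. We need one majorant that serves all $\alpha$.

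A similar exchange of quantifiers appears in T. Ruf's work on non-separably valued Orlicz spaces \cite{Ruf}. There, measurable selections are available on each separable subspace $W$ of the range space but not on the whole space. The remedy is to collect the separable data in the single function $\essinf_W \inf_{x \in W} f(\cdot, x)$, which is attained by one $W$ and can be interchanged with the integral \cite[Thm. 2.1]{Ruf}. In the same manner, we collect the Muckenhoupt characteristics of a weight $v$ in the function
\begin{equation} \label{eq. characteristic}
	[v] = \esssup_{\beta < \omega_1} \, \sup_{F \in \FF_\beta} \, (E_F v) \, (E_F v^{-1}).
\end{equation}
Here $\FF_\beta$ is a countable family of finite subsets of $\beta$ and $E_F$ is the conditional expectation onto the coordinates in $F$. This essential supremum is again attained on one separable subspace, and we prove for conjugate exponents $r, r'$ the interchange criterion
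\begin{equation} \label{eq. interchange}
	\tfrac{1}{2} \| u \|_{r'} \le \sup \Big\{ \int u v \, d \mu \; \Big| \; \| v \|_r \le 1, \; [v] \le K_r \Big\} \le \| u \|_{r'}, \quad u \ge 0.
\end{equation}
This scheme resembles that of \cite{Ruf}; none of its theorems is needed.

Attainment only makes the problem countable. The bound on $[v]$ is the new part, and it has two sources. First, the enumerations of the countable ordinals can be chosen so that any two of the finite sets $F$ intersect in an initial segment of one of them. Second, cylinders over such sets obey an overlap inequality, which follows from Reimer's theorem on the disjoint occurrence of events \cite{Reimer}. We do not obtain a maximal inequality from it. We obtain that the cylinders on which a function has large mean can each be covered up to a fraction $a$ by one set, at a cost only slightly larger than $a^{-1}$. This rate is just enough to reach every $p$.
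\newline

\emph{Open and follow-up questions}: We do not decide the densities $\aleph_n$ with $2 \le n < \omega$, which are the only ones now left. Our overlap inequality uses that the traces of later sets on an earlier one form a chain, and we know of no substitute for this on $\omega_2$. We also do not know whether the maximal operator $f \mapsto \esssup_F |E_F f|$ of our family is bounded on $L_p$ for some $p < \infty$.
\newline

\emph{Structure of the paper}: in \S\ref{sec. coherent} we define coherent families of finite sets and construct one on $\omega_1$ in Proposition \ref{prop. chains}.

\S\ref{sec. covering} is the core of the paper and deals with finite products only. It contains the overlap inequality Lemma \ref{lem: overlap} and the covering Theorem \ref{thm. covering}.

In \S\ref{sec. weights} we turn coverings into weights and prove (\ref{eq. interchange}) in Theorem \ref{thm. interchange}.

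In \S\ref{sec. basis} we define the basis and prove our main result, Theorem \ref{thm. basis}. We then treat other measures and Orlicz spaces. The appendix states the classical theorems that we use.
\newline

\emph{Remark on notation}: scalars are real and $\N = \{0, 1, \dots\}$. An ordinal is the set of its predecessors. For a set $I$, the space $\Om_I = \{-1,1\}^I$ carries the uniform product probability $\mu$, and $r_i(x) = x_i$. For $J \subset I$ we regard functions on $\Om_J$ as functions on $\Om_I$ and denote by $E_J$ the conditional expectation onto them. By independence, $E_F E_J = E_{F \cap J}$. A \emph{cylinder over} a finite set $F \subset I$, called its base, is a set $\{ y \in \Om_I \mid y|_F = x|_F \}$ with $x \in \Om_I$. The mean of $g$ over a cylinder $Q$ is $\av{g}{Q}$ and the indicator of $A$ is $\chi_A$. The exponent conjugate to $r$ is $r'$.

\section{Coherent families of finite sets} \label{sec. coherent}

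In this section we choose the enumerations of the countable ordinals. The analysis in \S\S\ref{sec. covering}--\ref{sec. weights} depends on just one of their properties, which we isolate first.

\subsection{Coherence}

Let $I$ be linearly ordered. The empty set counts as an initial segment of every subset of $I$.

\begin{definition}[coherent family] \label{def. coherent}
	A non-empty family $\FF$ of finite subsets of $I$ is \emph{coherent} if for all $F, G \in \FF$ the set $F \cap G$ is an initial segment of $F$ or of $G$.
\end{definition}

If $\FF$ is coherent and $J \subset I$, then so is the trace $\{ F \cap J \mid F \in \FF \}$. For finite sets $F \ne G$ we write $F \prec G$ if the least element of the symmetric difference $F \triangle G$ belongs to $G$. This is the lexicographic order of the indicator functions, hence a linear order.

\begin{lemma} \label{lem: lexicographic}
	Let $\FF$ be coherent and $F, G \in \FF$ with $F \preceq G$. Then $F \cap G$ is an initial segment of $F$. In particular, for fixed $F \in \FF$, the sets $F \cap G$ with $F \preceq G \in \FF$ form a chain under inclusion.
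\end{lemma}

\begin{proof}
	Otherwise there are $j \in F \setminus G$ and $i \in F \cap G$ with $j < i$. By coherence, $F \cap G$ is then an initial segment of $G$, so that every element of $G \setminus F$ exceeds $i$. Hence the least element of $F \triangle G$ belongs to $F$, that is, $G \prec F$.
\end{proof}

\subsection{The construction on $\omega_1$}

A \emph{full chain} in a countable ordinal $\alpha$ is an increasing sequence of sets $C_n$ with $|C_n| = n$ and union $\alpha$. It is indexed by $n \le \alpha$ if $\alpha$ is finite and by $n \in \N$ otherwise.

\begin{proposition} \label{prop. chains}
	One can choose a full chain $(C_{\alpha, n})_n$ in every $\alpha < \omega_1$ such that each $C_{\alpha, n}$ belongs to
	$$
	\FF_\alpha = \{ \emptyset \} \cup \big\{ C_{\beta, m} \cup \{ \beta \} \; \big| \; \beta < \alpha, \; m \text{ an index of the chain in } \beta \big\}.
	$$
	The family $\FF_{\omega_1} = \bigcup_{\alpha < \omega_1} \FF_\alpha$ is coherent and contains all initial segments of its members.
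\end{proposition}

\begin{proof}
	We proceed by recursion. Suppose the chains have been chosen for all $\beta < \alpha$. Then $\FF_\alpha$ has two properties.

	First, every finite set $S \subset \alpha$ is contained in a member of $\FF_\alpha$. Indeed, if $S \ne \emptyset$ and $\beta = \max S$, then $S \subset C_{\beta, m} \cup \{ \beta \}$ for some $m$.

	Second, if $F \subsetneq G$ are members of $\FF_\alpha$, there is $G' \in \FF_\alpha$ with $F \subset G' \subset G$ and $|G'| = |G| - 1$. To see this, write $G = C_{\beta, m} \cup \{ \beta \}$. If $\beta \notin F$, take $G' = C_{\beta, m} \in \FF_\beta$. If $\beta \in F$, then $\beta = \max F$, hence $F = C_{\beta, k} \cup \{ \beta \}$ with $k < m$, and we take $G' = C_{\beta, m - 1} \cup \{ \beta \}$.

	As $\alpha$ is countable, the first property yields an increasing sequence in $\FF_\alpha$ that starts with $\emptyset$ and has union $\alpha$. By the second property, we may fill its gaps to obtain a full chain. This completes the recursion.

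	Deleting the largest element of a non-empty member of $\FF_{\omega_1}$ gives another member, whence the claim on initial segments. Finally, let $F, G \in \FF_{\omega_1}$ intersect and set $\beta = \max (F \cap G)$. The initial segments $F \cap (\beta + 1)$ and $G \cap (\beta + 1)$ are members with largest element $\beta$. Thus both have the form $C_{\beta, m} \cup \{ \beta \}$, so that one contains the other. The smaller one equals $F \cap G$, which proves coherence.
\end{proof}

The combinatorics of this section is not new. The recursion is essentially Ditor's construction of a lattice of size $\aleph_1$ in which every element has finitely many predecessors and at most two lower covers \cite{Ditor}. Coherent families also arise from Todorcevic's function $\rho$ \cite{Todorcevic}, and Lemma \ref{lem: lexicographic} is akin to the lexical orderings of totally balanced matrices \cite{Lubiw}.

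\section{A covering theorem} \label{sec. covering}

We show that the cylinders on which a function has large mean can be almost covered by a set of controlled measure. Throughout this section, $I$ is finite, $\FF$ is a coherent family in $I$, and every cylinder has its base in $\FF$. No constant will depend on $I$ or $\FF$.

\subsection{The overlap inequality}

\begin{definition}[ordered and sparse sequences] \label{def. sparse}
	A finite sequence of cylinders $Q_1, \dots, Q_m$ with bases $F_1, \dots, F_m$ is \emph{ordered} if $F_1 \preceq \dots \preceq F_m$. We associate with it
	$$
	N = \sum_{k = 1}^m \chi_{Q_k}, \qquad \theta_k = \frac{\mu \big( Q_k \setminus \bigcup_{l < k} Q_l \big)}{\mu(Q_k)}.
	$$
	It is \emph{$\delta$-sparse} if it is ordered and $\theta_k \ge \delta$ for all $k$.
\end{definition}

Every family of cylinders can be arranged as an ordered sequence. A subsequence of an ordered sequence is ordered, and passing to it can only increase the numbers $\theta_k$ of the remaining cylinders.

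\begin{lemma} \label{lem: overlap}
	For every ordered sequence of cylinders and every integer $j \ge 1$,
	\begin{equation} \label{eq. overlap}
		\sum_{k = 1}^m \theta_k \, \mu \big( Q_k \cap \{ N \ge j \} \big) \le j \, \mu ( N \ge j ).
	\end{equation}
\end{lemma}

\begin{proof}
	We identify $Q_k$, with its normalized measure, with the cube $\Om_{I \setminus F_k}$. In this cube we consider the events
	$$
	A_k = Q_k \cap \bigcup_{l < k} Q_l, \qquad B_k = Q_k \cap \{ N \ge j \}
	$$
	and their disjoint occurrence $A_k \square B_k \subset Q_k$. The relative measure of $A_k$ is $1 - \theta_k$. Hence Reimer's Theorem \ref{thm. Reimer} gives
	\begin{equation} \label{eq. Reimer applied}
		\mu ( A_k \square B_k ) \le (1 - \theta_k) \, \mu(B_k).
	\end{equation}

	We claim that a point $x$ with $N(x) = n > j$ belongs to $A_k \square B_k$ for at least $n - j$ indices $k$. Let $k_0$ be the least index with $x \in Q_{k_0}$. By Lemma \ref{lem: lexicographic}, we may label the other indices of cylinders containing $x$ as $k_1, \dots, k_{n - 1}$ in such a way that
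	\begin{equation} \label{eq. nested traces}
		F_{k_0} \cap F_{k_1} \subset F_{k_0} \cap F_{k_2} \subset \dots \subset F_{k_0} \cap F_{k_{n - 1}}.
	\end{equation}
	Let $j \le i \le n - 1$ and $k = k_i$. By (\ref{eq. nested traces}), the sets
	$$
	X = F_{k_0} \setminus F_k, \qquad Y = ( F_{k_1} \cup \dots \cup F_{k_i} ) \setminus F_k
	$$
	are disjoint subsets of $I \setmin F_k$. Every $y \in Q_k$ agrees with $x$ on $F_k$. If $y$ also agrees with $x$ on $X$, then $y \in Q_{k_0}$, hence $y \in A_k$ because $k_0 < k$. If $y$ agrees with $x$ on $Y$, then $y$ lies in each of $Q_{k_1}, \dots, Q_{k_i}$, hence $y \in B_k$ because $i \ge j$. Thus $x \in A_k \square B_k$, and the claim is proved.

	Integrating the claim and using (\ref{eq. Reimer applied}), we find
	$$
	\int (N - j)^+ \, d \mu \le \sum_k \mu(B_k) - \sum_k \theta_k \, \mu(B_k).
	$$
	Since
	$$
	\sum_k \mu(B_k) = \int_{\{ N \ge j \}} N \, d \mu = \int (N - j)^+ \, d \mu + j \, \mu( N \ge j ),
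	$$
	this is (\ref{eq. overlap}).
\end{proof}

For sparse sequences, (\ref{eq. overlap}) is a reverse weak type inequality. It implies higher integrability of $N$ as in Gehring's lemma \cite{Gehring}.

\begin{lemma} \label{lem: sparse}
	Let $1 < s < \infty$, $1/s < \delta \le 1$, $\lambda > 0$ and $g \ge 0$. If $Q_1, \dots, Q_m$ is $\delta$-sparse and $\av{g}{Q_k} \ge \lambda$ for all $k$, then
	$$
	\sum_k \mu(Q_k) \le \big[ ( \delta - 1/s ) \lambda \big]^{-s} \int g^s \, d \mu.
	$$
\end{lemma}

\begin{proof}
	Set $q = s'$ and $\sigma = \sum_k \mu(Q_k)$, which we may assume positive. For real $t > 0$, Lemma \ref{lem: overlap} with $j = \lceil t \rceil$ gives
	$$
	\delta \int_{\{ N \ge t \}} N \, d \mu \le (t + 1) \, \mu( N \ge t ).
	$$
	We multiply by $(q - 1) t^{q - 2}$ and integrate over $t > 0$. As $(q - 1)/q = 1/s$, we obtain
	$$
	( \delta - 1/s ) \int N^q \, d \mu \le \int N^{q - 1} \, d \mu \le \| N \|_q^{q - 1} \, \mu( N \ge 1 )^{1/q}.
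	$$
	Hence $\| N \|_q \le ( \delta - 1/s )^{-1} \sigma^{1/q}$. Consequently
	$$
	\lambda \sigma \le \int g N \, d \mu \le ( \delta - 1/s )^{-1} \sigma^{1/q} \, \| g \|_s,
	$$
	and the claim follows by solving for $\sigma$.
\end{proof}

\subsection{Almost coverings}

Lemma \ref{lem: sparse} and a greedy selection cover a fixed fraction of each cylinder. To cover all but a fraction $a$ with good dependence on $a$, we use the case $j = 2$ of (\ref{eq. overlap}) in a variational problem.

\begin{theorem} \label{thm. covering}
	For $1 < s < \infty$ there is a constant $C_s$ with the following property. Given $g \ge 0$, $\lambda > 0$ and $0 < a \le 1$, there exists $U \subset \Om_I$ such that
	\begin{equation} \label{eq. covering}
		\mu(U) \le C_s (a \lambda)^{-s} \int g^s \, d \mu
	\end{equation}
	and $\mu( Q \setminus U ) \le a \, \mu(Q)$ for every cylinder $Q$ with $\av{g}{Q} \ge \lambda$.
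\end{theorem}

\begin{proof}
	Let $\QQ$ be the finite family of cylinders $Q$ with $\av{g}{Q} \ge \lambda$ and set $\e = 1 - 1/s$.

	\emph{Step 1: sparse sequences in $\QQ$ have small mass.} We arrange $\QQ$ as an ordered sequence and go through it, keeping a cylinder if the part of it not covered by those kept before has relative measure at least $1 - \e/2$. Let $A$ be the union of the kept cylinders. They form a $(1 - \e/2)$-sparse sequence, so that by Lemma \ref{lem: sparse}
	\begin{equation} \label{eq. A small}
		\mu(A) \le ( \e \lambda / 2 )^{-s} \int g^s \, d \mu.
	\end{equation}
	Every $Q \in \QQ$, whether kept or not, satisfies $\av{\chi_A}{Q} \ge \e/2$. We apply Lemma \ref{lem: sparse} once more, with $(2/\e, \e, \e/2, \chi_A)$ in place of $(s, \delta, \lambda, g)$. It shows that every $\e$-sparse sequence in $\QQ$ satisfies
	\begin{equation} \label{eq. M}
		\sum_k \mu(Q_k) \le M := ( \e / 2 )^{-4/\e} \mu(A).
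	\end{equation}

	\emph{Step 2: the part covered exactly once.} For a subfamily $\RR \subset \QQ$, arranged as an ordered sequence $Q_1, \dots, Q_m$, we set
	$$
	u(\RR) = \mu( N \ge 1 ), \qquad e(\RR) = \mu( N = 1 ), \qquad \sigma(\RR) = \sum_k \mu(Q_k).
	$$
	We claim that
	\begin{equation} \label{eq. exactly once}
		( 1 + 1/s ) \, e(\RR) \le u(\RR) + M.
	\end{equation}
	By the definition of $\theta_k$ and by Lemma \ref{lem: overlap} with $j = 2$,
	$$
	\sum_k \theta_k \, \mu(Q_k) = u, \qquad \sum_k \theta_k \, \mu \big( Q_k \cap \{ N \ge 2 \} \big) \le 2 (u - e).
	$$
	The sets $Q_k \cap \{ N = 1 \}$ partition $\{ N = 1 \}$. Subtracting, we therefore obtain
	$$
	2 e - u \le \sum_k \theta_k \, \mu \big( Q_k \cap \{ N = 1 \} \big) \le \e \, e + \sum_{k \colon \theta_k \ge \e} \mu(Q_k).
	$$
	The cylinders in the last sum form an $\e$-sparse sequence, so this sum is at most $M$ by (\ref{eq. M}). As $2 - \e = 1 + 1/s$, we have proved (\ref{eq. exactly once}).

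	\emph{Step 3: the variational problem.} For $0 < t \le 1$ let
	$$
	\Psi(t) = \max_{\RR \subset \QQ} \big[ u(\RR) - t \, \sigma(\RR) \big],
	$$
	the empty family being allowed. Let $\RR_t$ be a maximizer and $U_t$ its union. Adding a cylinder to $\RR_t$ does not increase the value, whence
	\begin{equation} \label{eq. almost covered}
		\mu( Q \setminus U_t ) \le t \, \mu(Q) \quad \forall Q \in \QQ.
	\end{equation}
	Neither does removing one. Thus for every $Q \in \RR_t$, the part of $Q$ covered by no other member of $\RR_t$ has measure at least $t \mu(Q)$. Summing over $Q$ gives $t \sigma(\RR_t) \le e(\RR_t)$. We insert this and $u(\RR_t) = \Psi(t) + t \sigma(\RR_t)$ into (\ref{eq. exactly once}) and find
	\begin{equation} \label{eq. slope}
		t \, \sigma(\RR_t) \le s \, [ \Psi(t) + M ].
	\end{equation}

	The function $\Psi$ is the maximum of finitely many affine functions. It is therefore continuous, and $\Psi'(t) = - \sigma(\RR_t)$ for all but finitely many $t$. By (\ref{eq. slope}), the function $t \mapsto t^s [ \Psi(t) + M ]$ is non-decreasing on $(0, 1]$. Moreover, $\Psi(1) = 0$ since $u \le \sigma$. Hence $\Psi(a) + M \le a^{-s} M$. Using (\ref{eq. slope}) again, we conclude
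	$$
	\mu(U_a) = \Psi(a) + a \, \sigma(\RR_a) \le (1 + s) \, a^{-s} M.
	$$
	By (\ref{eq. A small}), (\ref{eq. M}) and (\ref{eq. almost covered}), the set $U = U_a$ is as required.
\end{proof}

The greedy selection of an ordered family, followed by an $L_q$-bound on its overlap, is the method of C\'ordoba and Fefferman \cite{CF} for the strong maximal function. Dyadic rectangles in the square are a special case of our cylinders: take two consecutive blocks of coordinates and let $\FF$ consist of the unions of an initial segment of each. In \cite{CF} the overlap is estimated by slicing along a fixed direction. A general coherent family offers no such direction. The sets $X$ and $Y$ in the proof of Lemma \ref{lem: overlap} depend on the point $x$, and this is why we need Reimer's theorem.

\section{An interchange criterion for weights} \label{sec. weights}

We now construct the common Muckenhoupt majorant. We first solve a two-weight problem on finite products and then pass to $\Om_{\omega_1}$ through a separable subspace.

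\subsection{Two weights on a finite product}

\begin{lemma} \label{lem: two weights}
	For $1 < r < \infty$ there is a constant $\Lambda_r \ge 1$ with the following property. Let $\FF$ be a coherent family in a finite set $I$ and let $w > 0$ be a function on $\Om_I$. Then there is a function $\tilde{w} > 0$ on $\Om_I$ with
	$$
	\| \tilde{w} \|_r \le \Lambda_r \| w \|_r, \qquad (E_F w) \, (E_F \tilde{w}^{-1}) \le 1 \quad \forall F \in \FF.
	$$
\end{lemma}

\begin{proof}
	We fix $s$ and $\tau$, depending only on $r$, with $1 < s < r$ and $s/r < \tau < 1$. For $k \in \Z$ and integers $i \ge 1$, let $U_{k, i}$ be the set provided by Theorem \ref{thm. covering} for
	$$
	g = g_k = w \chi_{\{ w > 2^{k - 1} \}}, \qquad \lambda = 2^{k - 1}, \qquad a = 2^{-i}.
	$$
	We define $V = \sup_{k, i} 2^{k - i \tau} \chi_{U_{k, i}}$. By (\ref{eq. covering}),
	\begin{align*}
		\int V^r \, d \mu
		& \le \sum_{k, i} 2^{(k - i \tau) r} \mu( U_{k, i} ) \\
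		& \le 2^s C_s \sum_{i \ge 1} 2^{i (s - \tau r)} \int w^s \sum_{k \colon 2^k < 2 w} 2^{k (r - s)} \, d \mu
		\le C \int w^r \, d \mu,
	\end{align*}
	where $C$ depends only on $r$. Both geometric series converge because $s < \tau r < r$.

	Let $Q$ be a cylinder and choose $k$ with $2^k \le \av{w}{Q} < 2^{k + 1}$. Then $\av{g_k}{Q} \ge 2^{k - 1}$. Setting $U_{k, 0} = \emptyset$, we thus have $\mu( Q \setminus U_{k, i} ) \le 2^{-i} \mu(Q)$ for all $i \ge 0$. As $\Om_I$ is finite, it follows that $Q$ is the union of the sets $(Q \cap U_{k, i}) \setminus U_{k, i - 1}$ over $i \ge 1$. The $i$-th of them has measure at most $2^{1 - i} \mu(Q)$, and $V \ge 2^{k - i \tau}$ on it. Hence $V > 0$ on $Q$ and
	$$
	\av{w}{Q} \, \av{V^{-1}}{Q} \le 2^{k + 1} \sum_{i \ge 1} 2^{1 - i} \, 2^{i \tau - k} = 4 \sum_{i \ge 1} 2^{i (\tau - 1)} =: C' < \infty.
	$$
	The function $\tilde{w} = C' V$ is as required.
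\end{proof}

\subsection{The interchange criterion}

From now on, $\Om = \Om_{\omega_1}$ and we fix the chains $C_{\alpha, n}$ and the families $\FF_\alpha$ of Proposition \ref{prop. chains}.

\begin{definition}[weight]
	A \emph{weight} is an integrable function $v$ on $\Om$ that is bounded below by a positive constant. Its \emph{characteristic} $[v]$ is the function (\ref{eq. characteristic}).
\end{definition}

An integrable function on $\Om$ agrees a.e. with a function of countably many coordinates, hence with a function on $\Om_\beta$ for some $\beta < \omega_1$. For a weight $v$ on $\Om_\beta$, the essential supremum in (\ref{eq. characteristic}) is attained at $\beta$. Indeed, for $F \in \FF_{\omega_1}$ we have $E_F v^{\pm 1} = E_{F \cap \beta} v^{\pm 1}$, and $F \cap \beta \in \FF_\beta$ by Proposition \ref{prop. chains}. The inequality $[v] \le K$ means that $\av{v}{Q} \av{v^{-1}}{Q} \le K$ for every cylinder $Q$ with base in $\FF_{\omega_1}$.

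\begin{theorem} \label{thm. interchange}
	Let $1 < r < \infty$ and $K_r = 2 \Lambda_r$. For every weight $w \in L_r(\Om)$ there is a weight $v$ with
	\begin{equation} \label{eq. majorant}
		v \ge w, \qquad \| v \|_r \le 2 \| w \|_r, \qquad [v] \le K_r.
	\end{equation}
	Consequently, (\ref{eq. interchange}) holds for all $0 \le u \in L_{r'}(\Om)$, the supremum being taken over weights.
\end{theorem}

\begin{proof}
	It suffices to find $v$ with the first two properties in (\ref{eq. majorant}) and
	\begin{equation} \label{eq. linear condition}
		\int (E_F f)^2 v \, d \mu \le K_r \int f^2 v \, d \mu \quad \forall F \in \FF_{\omega_1}, \; f \in L_\infty(\Om).
	\end{equation}
	Indeed, for a cylinder $Q$ over $F$, the choice $f = v^{-1} \chi_Q$ gives $\av{v}{Q} \av{v^{-1}}{Q} \le K_r$.

	Suppose first that $w$ is a function on $\Om_J$ for a finite set $J$. We apply Lemma \ref{lem: two weights} repeatedly to the trace of $\FF_{\omega_1}$ on $J$, setting $w_0 = w$ and $w_{n + 1} = \tilde{w}_n$. Since $E_F$ and $E_{F \cap J}$ agree on functions on $\Om_J$, we have $(E_F w_n)(E_F w_{n + 1}^{-1}) \le 1$ for all $F \in \FF_{\omega_1}$. The conditional Cauchy-Schwarz inequality yields for $f \in L_\infty(\Om)$
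	$$
	\int (E_F f)^2 w_n \, d \mu \le \int E_F ( f^2 w_{n + 1} ) \, (E_F w_{n + 1}^{-1}) \, (E_F w_n) \, d \mu \le \int f^2 w_{n + 1} \, d \mu.
	$$
	Therefore $v = \sum_{n \ge 0} K_r^{-n} w_n$ satisfies (\ref{eq. linear condition}). Clearly $v \ge w$, and $\| v \|_r \le 2 \| w \|_r$ because $\| w_n \|_r \le \Lambda_r^n \| w \|_r$.

	In general, $w$ lies in a separable subspace $L_r(\Om_\beta)$ with $\omega \le \beta < \omega_1$. The weights $E_{C_{\beta, n}} w$ converge to $w$ in $L_r$ and have norm at most $\| w \|_r$. Let $v_n$ be their majorants from the first case. A subsequence of $v_n$ converges weakly in $L_r(\Om_\beta)$. Its limit $v$ satisfies $v \ge w$ and $\| v \|_r \le 2 \| w \|_r$. It also satisfies (\ref{eq. linear condition}), both sides of which are continuous linear functionals of $v$.

	Ad (\ref{eq. interchange}): the upper bound is H\"older's inequality. For the lower bound, note that $\| u \|_{r'}$ is the supremum of $\int u w \, d \mu$ over the weights $w$ with $\| w \|_r \le 1$. If $v$ is the majorant of such a $w$, then $v/2$ is admissible in (\ref{eq. interchange}).
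\end{proof}

The summation that turns two weights into one is the iteration of Rubio de Francia. The use of weighted inequalities to prove vector valued ones, which comes next, is likewise standard; see \cite{GR} for both.

\section{Unconditional bases} \label{sec. basis}

We define the basis and deduce its unconditionality from Theorem \ref{thm. interchange}. The results for other measures and for Orlicz spaces then follow from classical theorems.

\subsection{The basis}

For $\alpha < \omega_1$ let $i(\alpha, n)$ be the element of $C_{\alpha, n + 1} \setminus C_{\alpha, n}$ whenever $C_{\alpha, n + 1}$ is defined. The Haar system of $\Om_\alpha$ for this enumeration of $\alpha$ is
$$
\HH_\alpha = \{ 1 \} \cup \bigcup_n \big\{ r_{i(\alpha, n)} \chi_Q \; \big| \; Q \text{ a cylinder over } C_{\alpha, n} \big\}.
$$
Its members of level less than $n$, together with $1$, form an orthogonal basis of the functions on $\Om_{C_{\alpha, n}}$.

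\begin{definition}[long Haar system]
	The \emph{long Haar system} is
	$$
	\HH = \{ 1 \} \cup \{ r_\alpha h \mid \alpha < \omega_1, \; h \in \HH_\alpha \}.
	$$
\end{definition}

\begin{theorem} \label{thm. basis}
	The long Haar system is an unconditional basis of $L_p(\{-1,1\}^{\omega_1})$ for every $1 < p < \infty$.
\end{theorem}

\begin{proof}
	Each $\HH_\alpha$ is orthogonal and $E_\alpha (r_\alpha h) = 0$ for $h \in \HH_\alpha$. Hence $\HH$ is orthogonal. A non-constant Walsh function $\prod_{i \in S} r_i$ with $\alpha = \max S$ is the product of $r_\alpha$ and a function on some $\Om_{C_{\alpha, n}}$. Thus $\lin \HH$ is the space of all functions of finitely many coordinates, which is dense in $L_p(\Om)$.

	Let $T \colon \lin \HH \to \lin \HH$ multiply each member of $\HH$ by a sign. We have to bound $T$ in the $L_p$-norm independently of the signs. For $p = 2$ this is orthogonality.

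	Let $p > 2$ and define $r$ by $r' = p/2$. For $f \in \lin \HH$ we have finite sums
	$$
	f = c + \sum_\alpha r_\alpha f_\alpha, \qquad T f = \pm c + \sum_\alpha r_\alpha g_\alpha,
	$$
	where $f_\alpha \in \lin \HH_\alpha$ and $g_\alpha$ arises from $f_\alpha$ by changing signs of its coefficients in $\HH_\alpha$. Taken in the order of the ordinals, the terms of either sum are martingale differences. By Theorem \ref{thm. Burkholder}, it therefore suffices to compare
	$$
	u_f = c^2 + \sum_\alpha f_\alpha^2, \qquad u_g = c^2 + \sum_\alpha g_\alpha^2
	$$
	in $L_{r'}(\Om)$.

	Let $v$ be a weight with $[v] \le K_r$. Given $\alpha$, choose $n$ such that $f_\alpha$ and $g_\alpha$ are functions on $\Om_J$ for $J = C_{\alpha, n}$, and set $\bar{v} = E_J v$. For $k \le n$ and a cylinder $Q$ over $C_{\alpha, k} \in \FF_{\omega_1}$, Jensen's inequality gives
	$$
	\av{\bar{v}}{Q} \, \av{\bar{v}^{-1}}{Q} \le \av{v}{Q} \, \av{v^{-1}}{Q} \le K_r.
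	$$
	Thus Theorem \ref{thm. weighted Haar} applies on $\Om_J$, with the coordinates listed as $i(\alpha, 0), i(\alpha, 1), \dots$, and yields
	$$
	\int g_\alpha^2 v \, d \mu = \int g_\alpha^2 \bar{v} \, d \mu \le D \int f_\alpha^2 \bar{v} \, d \mu = D \int f_\alpha^2 v \, d \mu
	$$
	for $D = D(K_r) \ge 1$. The same $v$ serves every $\alpha$, so we may sum to obtain $\int u_g v \, d \mu \le D \int u_f v \, d \mu$. Taking the supremum over all such $v$ with $\| v \|_r \le 1$, we conclude from (\ref{eq. interchange}) that $\| u_g \|_{r'} \le 2 D \| u_f \|_{r'}$. Hence
	$$
	\| T f \|_p \le b_p \| u_g \|_{r'}^{1/2} \le b_p \sqrt{2 D} \, \| u_f \|_{r'}^{1/2} \le b_p^2 \sqrt{2 D} \, \| f \|_p
	$$
	with the constant $b_p$ of Theorem \ref{thm. Burkholder}.

	Finally, let $1 < p < 2$. By orthogonality, $\int (T f) g \, d \mu = \int f (T g) \, d \mu$ for $f, g \in \lin \HH$. As $\lin \HH$ is dense in $L_{p'}(\Om)$, the bound for $p'$ implies the same bound for $p$.
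\end{proof}

\subsection{Other measures and Orlicz spaces}

\begin{corollary} \label{cor. general measure}
	Let $1 < p < \infty$ and let $\nu$ be any measure such that $L_p(\nu)$ has density character at most $\aleph_1$. Then $L_p(\nu)$ has an unconditional basis whose constant in (\ref{eq. unconditional}) depends only on $p$.
\end{corollary}

\begin{proof}
	By Theorem \ref{thm. Maharam}, $L_p(\nu)$ is isometric to an $\ell_p$-sum of spaces $L_p(\Om_\kappa)$ with $\kappa \in \{ 0, \omega, \omega_1 \}$. The members of $\HH$ that are functions on $\Om_\kappa$ span a dense subspace of $L_p(\Om_\kappa)$, hence form an unconditional basis with the constant of Theorem \ref{thm. basis}. The union of these bases over all summands is an unconditional basis of the sum with the same constant.
\end{proof}

\begin{corollary} \label{cor. independence}
	Let $1 < p < \infty$ with $p \ne 2$. If ZFC is consistent, then it neither proves nor refutes that $L_p(\{-1,1\}^{\R})$ has an unconditional basis.
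\end{corollary}

\begin{proof}
	The space has density character $2^{\aleph_0}$. It has an unconditional basis if $2^{\aleph_0} = \aleph_1$ by Theorem \ref{thm. basis}, and has none if $2^{\aleph_0} > \aleph_\omega$ by Theorem \ref{thm. ER}. Each hypothesis is consistent relative to ZFC.
\end{proof}

\begin{corollary} \label{cor. Orlicz}
	Let $\varphi$ be a Young function such that $\varphi$ and its conjugate are finite and satisfy the $\Delta_2$-condition at infinity. Then the long Haar system is an unconditional basis of the Orlicz space $L_\varphi(\{-1,1\}^{\omega_1})$.
\end{corollary}

\begin{proof}
	The sign changes are uniformly bounded on $L_\varphi$ by Theorems \ref{thm. basis} and \ref{thm. Boyd}. By the $\Delta_2$-condition, simple functions are dense in $L_\varphi$ and $\| \chi_A \|_\varphi \to 0$ as $\mu(A) \to 0$. Since every measurable set can be approximated in measure by finite unions of cylinders, $\lin \HH$ is dense.
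\end{proof}

\appendix

\section{Classical results} \label{sec. appendix}

We state here the published theorems on which the paper relies. The proof of Theorem \ref{thm. basis} needs only the first three.

For a finite set $J$ and $A, B \subset \Om_J$, the \emph{disjoint occurrence} $A \square B$ is the set of $x \in \Om_J$ for which there exist disjoint sets $X, Y \subset J$ such that every $y$ with $y|_X = x|_X$ lies in $A$ and every $y$ with $y|_Y = x|_Y$ lies in $B$. The following inequality was conjectured by van den Berg and Kesten \cite{BK}, who proved it for increasing events.

\begin{theorem}[Reimer \cite{Reimer}] \label{thm. Reimer}
	For all $A, B \subset \Om_J$ one has $\mu( A \square B ) \le \mu(A) \, \mu(B)$.
\end{theorem}

\begin{theorem}[Burkholder \cite{Burkholder}] \label{thm. Burkholder}
	For $1 < p < \infty$ there is $b_p$ such that every finite martingale difference sequence $d_0, \dots, d_m$ in $L_p$ satisfies
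	$$
	b_p^{-1} \Big\| \Big( \sum_k d_k^2 \Big)^{1/2} \Big\|_p \le \Big\| \sum_k d_k \Big\|_p \le b_p \Big\| \Big( \sum_k d_k^2 \Big)^{1/2} \Big\|_p.
	$$
\end{theorem}

The next theorem is the unconditionality of the Haar system for dyadic $A_2$-weights. It is proved, with sharp dependence on $K$, in \cite{Wittwer} and for general filtrations in \cite{Lacey}.

\begin{theorem} \label{thm. weighted Haar}
	For $K \ge 1$ there is $D(K) \ge 1$ with the following property. Let $v > 0$ be a function on $\{-1,1\}^n$ such that $\av{v}{Q} \av{v^{-1}}{Q} \le K$ whenever $Q$ is a cylinder over the first $k$ coordinates, $0 \le k \le n$. If $g$ arises from $f$ by changing signs of its Haar coefficients, then $\int g^2 v \, d \mu \le D(K) \int f^2 v \, d \mu$.
\end{theorem}

\begin{theorem}[Maharam, see \cite{LaceyBook}] \label{thm. Maharam}
	For $1 \le p < \infty$ and any measure $\nu$, the space $L_p(\nu)$ is isometric to an $\ell_p$-sum of spaces $L_p(\Om_\kappa)$, where each $\kappa$ is zero or an infinite cardinal. For infinite $\kappa$, the density character of $L_p(\Om_\kappa)$ is $\kappa$.
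\end{theorem}

\begin{theorem}[Enflo and Rosenthal \cite{ER}] \label{thm. ER}
	Let $\nu$ be finite and $1 < p < \infty$ with $p \ne 2$. If $L_p(\nu)$ has density character at least $\aleph_\omega$, then it is not isomorphic to a subspace of a Banach space with an unconditional basis.
\end{theorem}

\begin{theorem}[Boyd, see \cite{BS}] \label{thm. Boyd}
	Let $\varphi$ be as in Corollary \ref{cor. Orlicz} and $\nu$ a non-atomic probability. There are $1 < p < q < \infty$ and $C$ such that every linear operator of norm at most one on both $L_p(\nu)$ and $L_q(\nu)$ has norm at most $C$ on $L_\varphi(\nu)$.
\end{theorem}

\end{document}
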